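\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\RR}{\mathcal R}
\newcommand{\OO}{\mathcal O}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\lin}{\operatorname{lin}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Maximum linearizations of the countable linear orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the maximal order type of the countable linear orders under
embeddability is
\[\vt_{\om_2}\bigl(\vp(\om_2+\om_1,0)\bigr)+1,\]
where $\vp$ is Veblen's function and $\vt_\Om$ collapses below $\Om$. For every
countable $\varepsilon$-number $\alpha$, the scattered orders of Hausdorff rank
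less than $\alpha$ have maximal order type
$\vt_{\om_1}(\vp(\om_1+\alpha,0))$. This solves a problem of Marcone and
Montalb\'an on a closed unbounded set of ranks. For the ranks in between we
give upper and lower bounds.
\end{abstract}
\maketitle

\section{Introduction}

The aim of this paper is to determine the type of the countable linear orders.
The \emph{type} $o(X)$ of a well quasi-order $X$, also called its length or
maximal order type, is the greatest ordinal obtained by identifying equivalent
elements and then linearizing \cite{DJP}. Fra\"iss\'e conjectured, and Laver
\cite{Laver} proved, that embeddability is a well quasi-order on the countable
linear orders. This quasi-order is stratified by Hausdorff rank.

\begin{defn}
For a limit ordinal $\alpha\le\om_1$, let $\LL_\alpha$ consist of the countable
scattered linear orders of Hausdorff rank less than $\alpha$. Let $\LL$ consist
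of all countable linear orders. Both are ordered by embeddability.
\end{defn}

Our results are the following. The collapsing function $\vt_\Om$ is recalled in
Section~\ref{secprelim}.

\begin{thm}\label{main}
Let $\alpha\le\om_1$ be an $\varepsilon$-number and $\Om>\alpha$ a regular
cardinal. Then
\[o(\LL_\alpha)=\vt_\Om\bigl(\vp(\Om+\alpha,0)\bigr).\]
In particular,
\[o(\LL)=\vt_{\om_2}\bigl(\vp(\om_2+\om_1,0)\bigr)+1.\]
\end{thm}

\begin{thm}\label{bounds}
Let $1\le\delta\le\om_1$ and let $\Om>\delta$ be an uncountable regular
cardinal. Then
\[o\bigl(\LL_{\om^{\om^\delta}}\bigr)\le\vt_\Om\bigl(\vp(\Om+\delta,0)\bigr)
\le o\bigl(\LL_{\om^{\om^{\om^{1+\delta}}}}\bigr).\]
\end{thm}

The problem of finding $o(\LL_\alpha)$ goes back to Marcone and Montalb\'an
\cite{MM}, who proved $o(\LL_\om)=\vp(2,0)$; see also \cite{Mopen}. We know of
no earlier exact value for $\alpha>\om$ or for $\LL$. When $\alpha>\om$ is not
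an $\varepsilon$-number we obtain only the bounds of Theorem~\ref{bounds}, and
the exact value remains open. Types of related orders on finite trees and on
transfinite sequences were computed recently in \cite{CP,Smirnov}.

The logical strength of Fra\"iss\'e's conjecture is a neighbouring question.
Upper bounds are due to Montalb\'an \cite{M17} and Freund \cite{Freund}, and
Freund, Kowalik and Manca \cite{FKM} express the latter bound by a collapsing
function. The preprint \cite{ATR} announces that $\mathsf{ATR}_0$ does not prove
the conjecture. We have not been able to compare its construction with our lower
bound, and claim no priority for anything the two may share. We work in
$\mathsf{ZFC}$ and make no claims about provability.

Theorem~\ref{bounds} is the central statement, and we prove it first for signed
trees. The lower bound rests on the device by which Altman and Weiermann
\cite[Proposition~4.1]{AW} code ordinals as lower sets in $\mathbb N^2$: each
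exponent of a Cantor normal form is paired with a running total, so that
domination of the pairs forces the lexicographic inequality. We apply this
device at every level of a Veblen normal form. Ordinal parameters are replaced
by natural numbers chosen along a branch of a tree, and a larger parameter is
represented by a number chosen later.

For the upper bound we exclude one element and estimate what remains, as in
\cite{AW}. The trees of a bad sequence are played against each other in the
manner of \cite{EMS,M17}. We then use ordinal-valued versions of the
Erd\H os--Rado tree argument \cite{ER} and of Galvin's lemma \cite{GP}. Veblen
bounds for Ramsey's theorem on barriers also appear in \cite{MMV}.

In Section~\ref{secapp} we pass from trees to linear orders.

\section{Signed trees and ordinal functions}\label{secprelim}

A sequence $x_1,x_2,\dots$ is \emph{bad} if $x_i\not\le x_j$ whenever $i<j$.
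We write $X^{\not\ge x}=\{y\in X:y\not\ge x\}$, and $X^*$ for the finite
sequences from $X$ in Higman's order.

\begin{prop}[\cite{DJP,KT,Schmidt}]\label{types}
Let $X,Y$ be well quasi-orders.
\begin{enumerate}
\item $o(X)$ is the rank of the tree of finite bad sequences. Thus
$o(X)=\sup_x\,(o(X^{\not\ge x})+1)$.
\item If $g\colon Y\to X$ and $g(y)\le g(y')$ implies $y\le y'$, then
$o(Y)\le o(X)$.
\item $o(X^*)\le\om^{\om^{o(X)+1}}$.
\end{enumerate}
\end{prop}

A \emph{signed tree} is a countable well-founded rooted tree whose nodes carry
signs $+$ and $-$. Trees grow downwards, and $\rk$ denotes rank. We write
$T\preceq T'$ if some sign-preserving map from $T$ to $T'$ sends strict
descendants to strict descendants. For nodes, $u\preceq v$ refers to the
subtrees rooted at them. If $u,v$ have the same sign and each child of $u$ is
$\preceq$ some strict descendant of $v$, then $u\preceq v$. Let $\TT_\alpha$
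consist of the signed trees of rank less than $\alpha$.

A signed tree $T$ determines a linear order $\lin(T)$. A single node gives
$\om$ or $\om^*$, according to its sign. Otherwise $\lin(T)$ is an $\om$-sum or
an $\om^*$-sum, according to the sign of the root, in which the order of each
immediate subtree occurs infinitely often.

\begin{prop}[\cite{Laver,M06,Minv}]\label{lin}
The signed trees are well quasi-ordered, and $T\preceq T'$ if and only if
$\lin(T)$ embeds in $\lin(T')$. For limit $\alpha\le\om_1$ we have
$\lin(T)\in\LL_\alpha$ if and only if $T\in\TT_\alpha$. Each member of
$\LL_\alpha$ is bi-embeddable with a finite sum of single points and orders
$\lin(T)$ with $T\in\TT_\alpha$.
\end{prop}

Let $\vp_g=\vp(g,\cdot)$ be the Veblen functions, starting from
$\vp_0(x)=\om^x$. Powers of $\om$ are called \emph{principal}. Nonzero ordinals
closed under $+$ and $\vp$ are called \emph{critical}. A principal $x$ is
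uniquely of the form $\vp(g,y)$ with $y<x$, and $g<x$ unless $x$ is critical
\cite{Schutte}. For $x\le y$, the ordinal $-x+y$ is the $z$ with $x+z=y$.

Fix an uncountable regular $\Om$. For critical $\xi<\Om$, let $C(\xi)$ be the
closure of $\xi\cup\{\Om\}$ under $+$ and $\vp$. Induction on its generation
shows the following. We have $C(\xi)\cap\Om=\xi$. With an ordinal, $C(\xi)$
contains the summands and exponents of its Cantor normal form, and with a
principal ordinal it contains the above $g$ and $y$. Hence $C(\xi)$ is closed
under products, natural sums and left subtraction. Moreover, if
$\Om b+\eta\in C(\xi)$ with $\eta<\Om$, then $\eta<\xi$. We call $\eta$ the
\emph{remainder} of $\Om b+\eta$.

\begin{defn}[compare \cite{RW}]
For $\sigma$ below the first critical ordinal above $\Om$, let
$\vt(\sigma)=\vt_\Om(\sigma)$ be the least critical $\xi<\Om$ such that
$\sigma\in C(\xi)$ and $\vt(\tau)<\xi$ for all $\tau\in C(\xi)$ with
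$\tau<\sigma$.
\end{defn}

Such a $\xi$ exists because $\Om$ is regular. From now on, fix $\delta<\Om$ with
$1\le\delta\le\om_1$ and put $\Theta=\vt(\vp(\Om+\delta,0))$. Note that
$\delta<\Theta$.

We iterate exponentiation as in \cite{FJ}. If $t=\om^{g_1}+\dots+\om^{g_k}$ in
Cantor normal form, let $e^t=\vp_{g_1}\circ\dots\circ\vp_{g_k}$, with $e^0$ the
identity. Each $e^t$ is strictly increasing, and takes principal values if
$t>0$. We have $e^1(x)=\om^x$ and $e^{s+t}=e^s\circ e^t$.

\begin{lem}\label{nf}
Every ordinal $x$ is uniquely of the form $e^t(y)$ with $y$ not principal. If
$x\in C(\xi)$, then $t,y\in C(\xi)$.
\end{lem}

\begin{proof}
If $e^t(y)=e^{t'}(y')$ with $t<t'$, then $y=e^{-t+t'}(y')$ is principal. This
gives uniqueness. The rest is an induction on $x$. If $x$ is not principal, take
$t=0$. Otherwise $x=\vp(g,x')$ with $x'=e^s(y)<x$, and $t=\om^g+s$ works.
\end{proof}

\section{Signed trees of bounded rank}

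Here we bound $o(\TT_\alpha)$ from both sides in terms of $\Theta$.

\subsection{The upper bound}

All sequences in this subsection are finite bad sequences of signed trees, so
their entries are distinct. We write $v\subseteq u$ if $v$ is a subsequence of
$u$. Concatenation is denoted by juxtaposition, $y$ is a single entry, and $s^-$
is $s$ without its first entry. We begin with two Ramsey-type estimates.

\begin{defn}
Let $\La>0$ be an ordinal. A \emph{scheme} on a sequence $Y$ consists of:
\begin{enumerate}
\item a \emph{level} $\ell(s)\le\La$ for each $s\subseteq Y$, with
$\ell(\emptyset)=\La$, such that $\ell(sy)<\ell(s)$ if $\ell(s)>0$, and
$\ell(sy)=0$ if $\ell(s)=0$;
\item a colour $c(s)\in\{+,-\}$ for each $s$ of level $0$, with $c(sy)=c(s)$;
\item an ordinal $\kappa(Z)$ for each homogeneous $Z\subseteq Y$, such that
$\kappa(Zy)<\kappa(Z)$ whenever $Zy\subseteq Y$ is homogeneous.
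\end{enumerate}
Here $Z$ is \emph{homogeneous} if all its subsequences of level $0$ have the
same colour.
\end{defn}

\begin{lem}\label{ramsey}
There is an assignment of ordinals $O(\Sigma)$ to schemes $\Sigma$ such that:
\begin{enumerate}
\item $O(\Sigma')<O(\Sigma)$ if the scheme $\Sigma'$ on $Yy$ extends the scheme
$\Sigma$ on $Y$;
\item $O(\Sigma)\in C(\xi)$ if all levels and all values of $\kappa$ lie in
$C(\xi)$;
\item $O(\Sigma)=e^{-1+\La}(\om^{\kappa(\emptyset)}\cdot2)$ if $Y$ is empty.
\end{enumerate}
\end{lem}

\begin{proof}
For $1\le\lambda\le\La+1$, a \emph{$\lambda$-position} is a pair $(Z,d)$ as
follows. We have $Z\subseteq Y$, and $d$ colours the subsequences of $Z$ of
level less than $\lambda$. It agrees with $c$ on level $0$, and $d(sy)=d(s)$
whenever $sy\subseteq Z$ and $\ell(s)<\lambda$. A \emph{successor} of $(Z,d)$ is
a $\lambda$-position $(Zy,d^+)$ with $d^+$ extending $d$. Thus $(Y,c)$ is a
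$1$-position. In a $(\La+1)$-position $d$ is constant, so $Z$ is homogeneous.

For $\lambda\le\La$ we attach to each $\lambda$-position $(Z,d)$ a finite set
$\Pi_\lambda(Z,d)$ of $(\lambda+1)$-positions $(Z',d')$, where $Z'\subseteq Z$
and $d'$ agrees with $d$ below level $\lambda$. We maintain the following
property: every colouring of the subsequences of $Z$ of level $\lambda$ agrees
with some member of $\Pi_\lambda(Z,d)$, where both are defined.

If $Z$ is empty, take all extensions of $d$. To pass from $(Z,d)$ to a successor
$(Zy,d^+)$, consider the colouring $s\mapsto d^+(sy)$ of the $s\subseteq Z$ of
level $\lambda$. Choose a member $(Z',d')$ agreeing with it, by a fixed rule
depending only on $Z$ and these colourings. Replace this member by all pairs
$(Z'y,d'')$ in which $d''$ extends $d'$, agrees with $d^+$ below level
$\lambda$, and is arbitrary on the new subsequences of level $\lambda$. These
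are successors of $(Z',d')$, and the property is preserved. If no subsequence of
$Z$ has level $\lambda$, then $\Pi_\lambda(Z,d)=\{(Z,d)\}$.

Put $o_{\La+1}(Z,d)=\kappa(Z)$. For $\lambda\le\La$ put
\begin{equation}\label{pool}
o_\lambda(Z,d)=e^{-\lambda+\lambda'}\Bigl(\,
\bigoplus_{\pi\in\Pi_{\lambda'}(Z,d)}\om^{o_{\lambda'+1}(\pi)}\Bigr),
\end{equation}
where $\lambda'$ is the least level $\ge\lambda$ of a subsequence of $Z$, and
$\oplus$ is the natural sum. This recursion is finite, and its value depends
only on $d$ and the restriction of the scheme to $Z$. Equation \eqref{pool}
remains true for any smaller $\lambda'\ge\lambda$: then
$\Pi_{\lambda'}(Z,d)=\{(Z,d)\}$, and we use $e^{s+t}=e^s\circ e^t$.

We claim that $o_\lambda$ strictly decreases from a position to its successors.
We induct on the number of levels $\ge\lambda$ occurring in the scheme. For
$\lambda=\La+1$ this is the condition on $\kappa$. Otherwise apply \eqref{pool}
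to both positions, with $\lambda'$ the least such level. In passing to the
successor, one summand is replaced by finitely many smaller powers of $\om$.
This proves the claim. Now $O(\Sigma)=o_1(Y,c)$ satisfies (1), and (2) and (3)
follow from \eqref{pool}.
\end{proof}

A \emph{family} is a nonempty set $\RR$ of sequences closed under subsequences.
It is a well-founded tree, whose rank we denote by $|\RR|$. For $u\in\RR$, the
family $\RR/u=\{v:uv\in\RR\}$ is contained in $\RR$, and
$|\RR|=\sup_y(|\RR/y|+1)$.

\begin{lem}\label{galvin}
Let $\RR$ be a family and $\OO$ a set of nonempty sequences. Let $\RR_0$ consist
of the members of $\RR$ with no subsequence in $\OO$. Let $\RR_1$ consist of the
members of $\RR$ each of whose subsequences lies in $\RR_0$ or has an initial
segment in $\OO$. If $\xi$ is critical and $|\RR_0|,|\RR_1|<\xi$, then
$|\RR|<\xi$.
\end{lem}

\begin{proof}
Give $v\in\RR_0$ the level $|\RR_0/v|+1$. Give any other $v\in\RR$ level $0$,
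and colour it $+$ exactly when its shortest initial segment outside $\RR_0$
lies in $\OO$.

Every homogeneous $Z\in\RR$ lies in $\RR_1$. This is clear if $Z\in\RR_0$.
Otherwise a shortest subsequence of $Z$ in $\OO$ has all its proper initial
segments in $\RR_0$, so it has colour $+$. Then all subsequences of $Z$ outside
$\RR_0$ have colour $+$, and hence have an initial segment in $\OO$.

Setting $\kappa(Z)=|\RR_1/Z|$, we obtain compatible schemes on all members of
$\RR$, with $\La=|\RR_0|+1$. Lemma~\ref{ramsey} gives
$|\RR|\le e^{-1+\La}(\om^{|\RR_1|}\cdot2)<\xi$.
\end{proof}

We turn to the trees. The \emph{alternation} of a node $u$ is
\[a(u)=\sup\{a(v)+1:\text{$v$ is below $u$ and has the opposite sign}\}.\]
If $v$ is below $u$, then $a(v)\le a(u)$, strictly so if the signs differ.

\begin{lem}\label{alt}
If $a(v)\ge2\cdot\rk(u)+1$, then $u\preceq v$.
\end{lem}

\begin{proof}
We induct on $\rk(u)$. Some $v'$, equal to or below $v$, has the sign of $u$ and
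satisfies $a(v')\ge2\cdot\rk(u)$. For a child $u'$ of $u$ we have
$a(v')>2\cdot\rk(u')+1$. So some strict descendant $v''$ of $v'$ has
$a(v'')\ge2\cdot\rk(u')+1$, and $u'\preceq v''$. Hence $u\preceq v'$.
\end{proof}

By recursion on length, we assign to each nonempty sequence $s$ a node $P(s)$ of
its first tree, and declare some sequences \emph{active}. A sequence of length
one is active, and $P$ is its root. For nonempty $s$, let $v=P(s^-y)$.
\begin{itemize}
\item If $s^-y$ is active and $v$ has the sign of $P(s)$, then $sy$ is active,
and $P(sy)$ is a child of $P(s)$ that is not $\preceq$ any strict descendant of
$v$.
\item Otherwise $sy$ is inactive and $P(sy)=P(s)$.
\end{itemize}
Both clauses maintain the invariant that, for $s$ of length at least two, $P(s)$
is not $\preceq$ any strict descendant of $P(s^-)$. The child in the first
clause exists because $P(s)\not\preceq v$. This follows from badness if $s$ has
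length one, and otherwise from the invariant, since $v$ is then a child of
$P(s^-)$. We write $a(s)=a(P(s))$; this never increases when $s$ is extended.

Fix nonzero $\alpha,\beta<\Om$. Let $W\subseteq\TT_\alpha$ be a set of trees in
which all alternations are less than $\om^\beta$. From here on sequences come
from $W$, and $\La=\Om\beta$.

\begin{defn}
A \emph{forecast} for a nonempty sequence $s$ is a pair $(f,r)$ with $f\le a(s)$
and $r<\Om$. If $f=a(s)$, its \emph{level} is $0$. Otherwise its level is
$\Om b+r+1<\La$, where $b$ is the leading exponent of $-f+a(s)$. A family $\RR$
\emph{obeys} the forecast if:
\begin{enumerate}
\item for all $u\in\RR$, the sequence $su$ is bad and $a(su)\ge f$;
\item if $f<a(s)$, the tree $\{u\in\RR:a(su)\ge f+\om^b\}$ has rank at most $r$.
\end{enumerate}
\end{defn}

Obeying a forecast is inherited by subfamilies.

\begin{lem}\label{guess}
Let $\xi<\Om$ be critical, and suppose that $su$ is bad and $a(su)\ge f_0$ for
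all $u\in\RR$. Suppose that every subfamily of $\RR$ obeying a forecast $(f,r)$
for $s$ with $f\ge f_0$ and $r<\xi$ has rank less than $\xi$. Then $|\RR|<\xi$.
\end{lem}

\begin{proof}
Write $-f_0+a(s)=\om^{b_0}+\dots+\om^{b_{k-1}}$ with non-increasing exponents,
and put $f_{j+1}=f_j+\om^{b_j}$. Let
\[\RR^j=\{u\in\RR:a(sv)\ge f_j\text{ for all }v\subseteq u\}.\]
We show $|\RR^j|<\xi$ by downward induction; this suffices, as $\RR^0=\RR$. The
family $\RR^k$ obeys $(f_k,0)$. For the inductive step, apply
Lemma~\ref{galvin} to $\RR^j$ and $\OO=\{v\in\RR:a(sv)<f_{j+1}\}$. Then
$\RR_0=\RR^{j+1}$. Any $u\in\RR_1$ with $a(su)\ge f_{j+1}$ has no initial
segment in $\OO$, so it lies in $\RR^{j+1}$. Thus $\RR_1$ obeys
$(f_j,|\RR^{j+1}|)$. Hence $|\RR_1|<\xi$, and so $|\RR^j|<\xi$.
\end{proof}

A \emph{state} on $Y$ assigns a forecast $(f(s),r(s))$ to each nonempty
$s\subseteq Y$. It must satisfy the following conditions for $sy\subseteq Y$
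with $s$ nonempty, where $b(s)$ denotes the exponent $b$ of the forecast for
$s$.
\begin{enumerate}
\item[(S1)] If $s$ has level $0$, then $f(sy)=f(s)$.
\item[(S2)] If $s$ has positive level and $a(sy)\ge f(s)+\om^{b(s)}$, then
$f(sy)=f(s)$ and $r(sy)<r(s)$.
\item[(S3)] If $s$ has positive level and $a(sy)<f(s)+\om^{b(s)}$, then
$f(sy)\ge f(s)$.
\end{enumerate}
Give $\emptyset$ the level $\La$, and colour each $s$ of level $0$ by the sign
of $P(s)$. For $Z\subseteq Y$, let $Z^{(j)}$ be $Z$ without its first $j$
entries, and let $k$ be least with $\ell(Z^{(k)})>0$. Put
\[\kappa(Z)=\begin{cases}(\La+1)\cdot\alpha+\ell(Z)&\text{if }k=0,\\
(\La+1)\cdot\rk P(Z)+\ell(Z^{(k)})&\text{if }k>0.\end{cases}\]

\begin{lem}
These data form a scheme.
\end{lem}

\begin{proof}
In case (S1) we have $a(sy)=a(s)$, so $sy$ has level $0$ and the colour of $s$.
In case (S2), $b$ is unchanged, so the level decreases and stays positive. In
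case (S3) we have $-f(sy)+a(sy)<\om^{b(s)}$, so the level decreases; also
$a(sy)<a(s)$, so $sy$ is active. Since sequences of length one are active, we
conclude:
\begin{equation}\label{act}
\text{if $\ell(s)>0$ and $\ell(sy)=0$, then $sy$ is active.}
\end{equation}

Let $Zy$ be homogeneous, and let $k$ be defined from $Z$ as above. The sequences
$Z^{(j)}y$ with $j<k$ have level $0$. If $\ell(Z^{(k)}y)>0$, then $k$ is
unchanged, the second summand of $\kappa$ decreases, and the first does not
increase. Suppose that $\ell(Z^{(k)}y)=0$. If $k=0$, then
$\kappa(Zy)<(\La+1)\cdot\alpha$. If $k>0$, then $Z^{(k)}y$ is active by
\eqref{act}. By homogeneity, $P(Z^{(j)})$ and $P(Z^{(j+1)}y)$ have the same sign
for each $j<k$. So $Z^{(k-1)}y,\dots,Z^{(0)}y$ are active in turn. Thus
$\rk P(Zy)<\rk P(Z)$, and again $\kappa(Zy)<\kappa(Z)$.
\end{proof}

For a state $S$, let $O(S)$ be the ordinal of its scheme, let $m(S)$ be the
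maximum of $\alpha$, $\beta$ and all $r(s)$, and put
\[\sigma(S)=\Om\cdot O(S)+m(S).\]
A family $\RR$ \emph{fits} a state on $Y$ if it obeys all its forecasts and $Yu$
is bad for all $u\in\RR$.

\begin{prop}\label{collapse}
If $\RR$ fits $S$, then $|\RR|\le\vt(\sigma(S))$.
\end{prop}

\begin{proof}
We induct on $O(S)$. Let $\xi=\vt(\sigma(S))$. Then $m(S)<\xi$, since $m(S)$ is
the remainder of $\sigma(S)\in C(\xi)$. It suffices to prove $|\RR/y|<\xi$ for
each one-term sequence $y\in\RR$.

Let $S'$ be a state on $Yy$ extending $S$, with $m(S')<\xi$. By
Lemma~\ref{ramsey} we have $\sigma(S')<\sigma(S)$ and $\sigma(S')\in C(\xi)$.
Hence $\vt(\sigma(S'))<\xi$. By the inductive hypothesis, every family fitting
such an $S'$ has rank less than $\xi$.

We now supply forecasts for the new subsequences $sy$. In case (S1) take
$(f(s),0)$. In case (S2) take $(f(s),r')$, where $r'<r(s)$ is the rank of $y$ in
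the tree $\{u\in\RR:a(su)\ge f(s)+\om^{b(s)}\}$. The family $\RR/y$ obeys these
forecasts and those of $S$.

List the remaining new subsequences as $s_1y,\dots,s_ky$. Put $f_i=f(s_i)$, or
$f_i=0$ if $s_i$ is empty. Then $a(s_iyu)\ge f_i$ for all $u\in\RR/y$. Call a
forecast $(f,r)$ for $s_iy$ \emph{admissible} if $f\ge f_i$ and $r<\xi$. We
claim that every subfamily of $\RR/y$ obeying admissible forecasts for
$s_1y,\dots,s_iy$ has rank less than $\xi$. For $i=k$, such a family fits a
state $S'$ as above. Lemma~\ref{guess} takes us from $i$ to $i-1$. The case
$i=0$ is the required inequality.
\end{proof}

This yields the upper bound, in the strict form needed in
Section~\ref{secapp}.

\begin{thm}\label{upper}
Let $\alpha=\om^{\om^\delta}$ and $T_0\in\TT_\alpha$. Then
$o(\TT_\alpha^{\not\ge T_0})<\Theta$.
\end{thm}

\begin{proof}
Choose $\beta<\om^\delta$ with $2\cdot\rk(T_0)+1<\om^\beta$. By
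Lemma~\ref{alt}, we may take $W=\TT_\alpha^{\not\ge T_0}$ above. The family of
all bad sequences from $W$ fits the state on the empty sequence. So
$o(W)\le\vt(\sigma)$, where
\[\sigma=\Om\cdot e^\La\bigl(\om^{(\La+1)\cdot\alpha+\La}\cdot2\bigr)
+\max(\alpha,\beta).\]
As $\La<\om^{\Om+\delta}$, the map $e^\La$ is a composite of functions $\vp_g$
with $g<\Om+\delta$. Hence $\sigma<\vp(\Om+\delta,0)$. As $\delta<\Theta$, we
have $\alpha,\beta<\Theta$, and so $\sigma\in C(\Theta)$. Therefore
$\vt(\sigma)<\Theta$.
\end{proof}

\subsection{The lower bound}

A \emph{word} is a map from a countable ordinal to $\{+,-\}$. We write
$w\preceq w'$ if $w$ is a subsequence of $w'$, and $w^\mu$ for the concatenation
of $\mu$ copies of $w$.

Given $w$ and $w'$, let $g(i)$ be the least position of $w'$ that has sign
$w(i)$ and exceeds $g(j)$ for all $j<i$. Then $w\preceq w'$ exactly when this
greedy map is total. In particular, a word of limit length embeds in $w'$ if all
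its proper initial segments do.

\begin{lem}\label{block}
Let $\mu=\om^{\om^p}$ and $\nu<\mu$, and let $w$ be nonempty. If
$w^\mu\preceq(z_1\cdots z_k)^\nu$, then $w^\mu\preceq z_i$ for some $i$.
\end{lem}

\begin{proof}
Otherwise there is $0<\rho<\mu$ such that $w^\rho$ embeds in no $z_i$. Write
$w^\mu=(w^\rho)^\mu$. The target consists of $k\cdot\nu<\mu$ blocks $z_i$, and
no copy of $w^\rho$ is mapped into a single block. So the first letters of the
$\mu$ copies land in strictly increasing blocks, which is impossible.
\end{proof}

\begin{lem}\label{game}
Suppose that Player~I names strictly descending positions of $w$, and that
Player~II must answer with strictly descending positions of $w'$ of the same
signs. If $w\not\preceq w'$, then I can leave II without an answer.
\end{lem}

\begin{proof}
Player I starts at the first position $i_0$ where $g$ is undefined. Any answer
is at most $g(i_1)$ for some $i_1<i_0$, and I plays $i_1$. The next answer is
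less than $g(i_1)$. By the minimality of $g(i_1)$, it is at most $g(i_2)$ for
some $i_2<i_1$, and so on. This cannot continue forever.
\end{proof}

A \emph{time} is an ordinal $\Om b+\eta$ with $b<\om^\delta$ and $\eta<\Om$. A
\emph{valuation} is a map $n$ from a finite set of nonzero ordinals below $\Om$
to the positive integers, extended by $n(0)=0$. Put
\[\mu_n(\Om b+\eta)=\om^{\om^{1+\om b+n(\eta)}}.\]
This is a countable ordinal greater than $\om$. We say that $n$ \emph{outruns}
$n'$ if $n'(\eta')<n(\eta)$ whenever $\eta'<\eta$ and both sides are defined. In
that case
\[\lambda'<\lambda\quad\text{implies}\quad\mu_{n'}(\lambda')<\mu_n(\lambda).\]
We assume throughout that valuations are defined on the remainders to which they
are applied, and we often omit the subscript.

Fix $1\le\beta<\om^\delta$ and let $\La=\Om\beta$. For $x<e^\La(0)$, write
$x=e^t(y)$ as in Lemma~\ref{nf}, and put $t(x)=t$. Then $t(x)<\La$. If $y=0$, we
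call $x$ a \emph{leaf}. Otherwise $y=\om^{y_1}+\dots+\om^{y_k}$ in Cantor normal
form with $k\ge2$, and we put $x_i=e^{t+1}(y_i)$. Then
\[x>x_1\ge\dots\ge x_k\qquad\text{and}\qquad t(x_i)>t(x).\]
Define the size $\|x\|=1+\sum_i\|x_i\|$ and the running totals
$N_i=\|x_1\|+\dots+\|x_i\|$. For a valuation $n$, define a word $[x]=[x]_n$ by
\[[x]=(+)^{\mu(\La+t)}\]
if $x$ is a leaf, and otherwise by
\[[x]=(p_1\cdots p_k)^{\mu(2\cdot t)},\qquad
p_i=\bigl([x_i]\,(-)^{\mu(\La+N_i)}\bigr)^{\mu(2\cdot t+1)}.\]
Note that $2\cdot t+1<\La$. We call the numbers $N_i$, at any depth of this
recursion, the \emph{tags} of $[x]$. They are all less than $\|x\|$. Every $[x]$
contains a $+$.

\begin{lem}\label{code}
If $x'<x<e^\La(0)$ and $n$ outruns $n'$, then $[x]_n\not\preceq[x']_{n'}$.
\end{lem}

\begin{proof}
Words built from $x'$ are primed and use $n'$. First note:
\begin{itemize}
\item[$(*)$] if $N$ exceeds all tags of $z$, where $z$ is $[x']$ or one of its
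factors $p_j'$, then $(-)^{\mu_n(\La+N)}\not\preceq z$.
\end{itemize}
Otherwise repeated use of Lemma~\ref{block} would embed this word in a word of
pluses or in a shorter word of minuses.

We induct on $\|x\|+\|x'\|$. Suppose that $[x]\preceq[x']$, and let $t=t(x)$ and
$t'=t(x')$.

Case 1. $x'$ is a leaf. Then $[x]$ contains no minus, so $x$ is a leaf too. From
$x'<x$ we get $t'<t$, so $[x]$ is longer than $[x']$.

Case 2. $x'$ is not a leaf, and either $x$ is a leaf or $t>t'$. The outer
exponent of $[x]$ has time greater than $2\cdot t'+1$. Since $[x]$ contains a
$+$, two uses of Lemma~\ref{block} give $[x]\preceq[x_j']$ for some $j$. As
$x_j'<x$, this contradicts the inductive hypothesis.

Case 3. Neither is a leaf, and $t<t'$. Then $x'=e^t(\om^z)$ for some $z$, and
$x'<x$ gives $x'\le x_1$. If $x'<x_1$, then $[x_1]\preceq[x']$ contradicts the
inductive hypothesis. If $x'=x_1$, the tag $N_1=\|x'\|$ contradicts $(*)$.

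Case 4. Neither is a leaf, and $t=t'$. Comparing Cantor normal forms, we find
$i$ with $x_j'=x_j$ for $j<i$ and $x_j'<x_i$ for all remaining $j$. By
Lemma~\ref{block}, $p_i\preceq p_j'$ for some $j$. If $j<i$, then $N_i$ exceeds
all tags of $p_j'$, contradicting $(*)$. If $j\ge i$, another use of
Lemma~\ref{block} gives $[x_i]\preceq[x_j']$, contradicting the inductive
hypothesis.
\end{proof}

Let $X_\beta$ be the least critical $\xi>\delta$ such that $\vt(\tau)<\xi$ for
all $\tau\in C(\xi)$ with $\tau<e^\La(0)$. Thus $X_\beta\le\Theta$. To each
$\xi<X_\beta$ and valuation $n$ we attach a word $H_\xi=H_\xi(n)$. There are
five \emph{kinds}.
\begin{enumerate}
\item[(0)] If $\xi<\delta$, let $H_\xi=(+)^{\mu(\Om\xi)}$.
\item[(1)] If $\xi=\delta$, let $H_\xi=(+)(-)^{\mu(0)}$.
\item[(2)] If $\xi>\delta$ is not principal, write $\xi=\eta+\zeta$ with
$\eta,\zeta<\xi$. Let $H_\xi=(+)^{\mu(\eta)}(-)^{\mu(\Om+\zeta)}$.
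\item[(3)] If $\xi>\delta$ is principal but not critical, write
$\xi=\vp(\eta,\zeta)$ with $\eta,\zeta<\xi$. Let
$H_\xi=(+)^{\mu(\eta)}(-)^{\mu(\Om\cdot2+\zeta)}$.
\item[(4)] If $\xi>\delta$ is critical, write $\xi=\vt(\tau)$ with
$\tau<e^\La(0)$. Let $H_\xi=[\tau]\,(-)^{\mu(\La\cdot3)}$.
\end{enumerate}
In (4), the minimality of $X_\beta$ gives a least $\tau\in C(\xi)$ below
$e^\La(0)$ with $\vt(\tau)\ge\xi$, and the definition of $\vt$ then gives
$\vt(\tau)=\xi$.

All times in $H_\xi$ have remainder $0$ or less than $\xi$. For kind (4) this
follows from Lemma~\ref{nf}, since $\tau,\La\in C(\xi)$. Choose a finite set
$K(\xi)$ of nonzero ordinals less than $\xi$ that contains all the nonzero
remainders. For kind (4), choose it large enough that $\tau$ is generated from
$K(\xi)\cup\{0,\Om\}$ by $+$ and $\vp$.

We also need the separator $H_\#=(-)^{\mu(\La\cdot4)}$. For all $\xi$ and all
valuations,
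\begin{equation}\label{sep}
H_\xi\not\preceq H_\#^\om\qquad\text{and}\qquad H_\#\not\preceq H_\xi^\om.
\end{equation}
The first holds because $H_\xi$ contains a $+$. The second holds because
$H_\xi^\om$ either contains no minus or is shorter than $H_\#$.

\begin{lem}\label{marker}
Let $\xi'<\xi<X_\beta$, where $\xi'$ exceeds every element of $K(\xi)$. If $n$
outruns $n'$, then $H_\xi(n)\not\preceq H_{\xi'}(n')^\om$.
\end{lem}

\begin{proof}
If $\xi'$ has kind (0), then $H_\xi$ either contains a minus or is longer than
$H_{\xi'}^\om$. So let $\xi'\ge\delta$. If $\xi$ has kind (2) or (3), then
$\eta,\zeta<\xi'<\xi$, so $\xi'$ is not principal or not critical, respectively.
Thus the kind of $\xi'$ is at most that of $\xi$. If it is smaller,
Lemma~\ref{block} shows that the final block of minuses in $H_\xi$ does not
embed in $H_{\xi'}^\om$.

Suppose that the kinds agree and that $H_\xi\preceq H_{\xi'}^\om$. For kinds (2)
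and (3), Lemma~\ref{block} gives $\eta\le\eta'$ and $\zeta\le\zeta'$, whence
$\xi\le\xi'$. For kind (4), let $\xi=\vt(\tau)$ and $\xi'=\vt(\tau')$. We have
$\tau\in C(\xi')$, so $\tau\le\tau'$ would imply $\xi\le\xi'$. Hence
$\tau'<\tau$. But Lemma~\ref{block} gives $[\tau]_n\preceq[\tau']_{n'}$,
contradicting Lemma~\ref{code}.
\end{proof}

We now build a signed tree for each $\xi<X_\beta$. The smallest set containing
$\xi$ and closed under $K$ is finite, by induction on $\xi$. List it as
$\xi_1<\dots<\xi_m=\xi$. First form a tree of \emph{boxes}, with $2m$ boxes on
each branch.
\begin{itemize}
\item For each $k\le m$ and each valuation $n$ on $\{\xi_1,\dots,\xi_{k-1}\}$,
there is a \emph{marker box} with index $\xi_k$ and word $H_{\xi_k}(n)$.
\item Its only child is a \emph{separator box} with word $H_\#$.
\item If $k<m$, the children of that separator are the marker boxes with index
$\xi_{k+1}$ whose valuations extend $n$.
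\end{itemize}
Replace each box, with word $H$, by the chain of positions of $H^\om$, placed
above all positions of its descendants. This gives a countable well-founded
signed poset $Q_\xi$. Let $T_\xi$ be the tree of finite strictly descending
sequences in $Q_\xi$. Each nonempty sequence has the sign of its last entry, and
the root has sign $+$.

\begin{prop}\label{reflect}
If $T_\xi\preceq T_{\xi'}$, then $\xi\le\xi'$.
\end{prop}

\begin{proof}
A map witnessing $T_\xi\preceq T_{\xi'}$ gives Player II a strategy for
answering every descending sequence in $Q_\xi$ by a descending sequence in
$Q_{\xi'}$ with the same signs. We play against this strategy. Let the branches
of II's tree have $2m'$ boxes.

When Player I enters a box with word $H$, he can play inside it until II is in a
box whose word $H'$ satisfies $H\preceq(H')^\om$. To do so, he starts in copy
number $2m'$ of $H$. As long as II's box fails the condition, I uses the next
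lower copy of $H$ and Lemma~\ref{game} to force II into a deeper box. This can
happen at most $2m'-1$ times.

Player I treats each box on his branch in this way. On leaving the separator
after the marker with index $\xi_k$, he chooses $n(\xi_k)$ greater than all
values of the valuation II has fixed so far. We claim that, when I finishes his
marker with index $\xi_k$, Player II is in a marker box with index at least
$\xi_k$.

Assume this for all earlier markers, and let $i<k$. By \eqref{sep}, when I chose
$n(\xi_i)$, Player II was in a separator box below a marker with index at least
$\xi_i$. So II had already fixed all her values $n'(\eta')$ with $\eta'<\xi_i$,
and these are less than $n(\xi_i)$. Thus $n$ outruns II's valuation.

When I finishes the marker with index $\xi_k$, \eqref{sep} shows that II is in a
marker box, say with index $\gamma$. This box lies below the separators just
mentioned, so $\gamma>\xi_i$ for all $i<k$. In particular, $\gamma$ exceeds
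every element of $K(\xi_k)$. Lemma~\ref{marker} now excludes $\gamma<\xi_k$,
which proves the claim.

Taking $k=m$, and noting that all of II's indices are at most $\xi'$, we obtain
$\xi\le\xi'$.
\end{proof}

The lower bound follows.

\begin{thm}\label{lower}
Let $\alpha=\om^{\om^{\om^{1+\delta}}}$. Then $o(\TT_\alpha)\ge\Theta$.
\end{thm}

\begin{proof}
Only finitely many times occur in the construction of $T_\xi$, so they lie below
$\Om b$ for some $b<\om^\delta$. For every valuation, the chain replacing a box
then has length less than $M=\om^{\om^{1+\om b}}$. Hence
$\rk(T_\xi)\le M\cdot2m<\alpha$. By Propositions~\ref{reflect} and~\ref{types},
$X_\beta\le o(\TT_\alpha)$ whenever $1\le\beta<\om^\delta$.

It remains to show that $X=\sup_\beta X_\beta$ equals $\Theta$. For
$\beta=\om^\gamma\cdot k$ we have $e^{\Om\beta}(0)=\vp_{\Om+\gamma}^k(0)$. As
$\gamma<\delta$ and $k<\om$ vary, these ordinals are cofinal in
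$\vp(\Om+\delta,0)$. The ordinals $X_\beta$ increase weakly with $\beta$. So
every $\tau\in C(X)$ with $\tau<\vp(\Om+\delta,0)$ lies in $C(X_\beta)$ and
below $e^{\Om\beta}(0)$ for some $\beta$, and then $\vt(\tau)<X$. Also $X$ is
critical and $\delta<X\le\Theta$, so $\vp(\Om+\delta,0)\in C(X)$. The definition
of $\Theta$ gives $X=\Theta$.
\end{proof}

\subsection{Combining the two bounds}

If $\delta$ is an $\varepsilon$-number, the ranks in Theorems~\ref{upper}
and~\ref{lower} both equal $\delta$. With Proposition~\ref{types}(1), we obtain:

\begin{thm}
Let $\alpha\le\om_1$ be an $\varepsilon$-number with $\alpha<\Om$. Then
\[o(\TT_\alpha)=\vt_\Om\bigl(\vp(\Om+\alpha,0)\bigr).\]
\end{thm}

\section{Application to linear orders}\label{secapp}

What remains is to check that forming finite sums does not spoil the upper
bound.

\begin{proof}[Proof of Theorem~\ref{bounds}]
By Propositions~\ref{lin} and~\ref{types}(2), we have
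$o(\TT_\alpha)\le o(\LL_\alpha)$ for limit $\alpha$. So the second inequality
follows from Theorem~\ref{lower}.

For the first, let $\alpha=\om^{\om^\delta}$ and $L\in\LL_\alpha$. Decompose $L$
as in Proposition~\ref{lin}, and place the finitely many resulting trees under a
new root. This gives $T_0\in\TT_\alpha$ such that $L$ embeds in $\lin(T_0)$. Let
$V$ consist of $\TT_\alpha^{\not\ge T_0}$ and one incomparable element, standing
for a single point. By Theorem~\ref{upper}, $o(V)<\Theta$.

If $L$ does not embed in $L'\in\LL_\alpha$, then a decomposition of $L'$ is a
sequence in $V^*$. An inequality between two such sequences gives an embedding
of the corresponding orders. Since $\Theta$ is critical,
\[o(\LL_\alpha^{\not\ge L})\le o(V^*)\le\om^{\om^{o(V)+1}}<\Theta.\]
As $L$ was arbitrary, $o(\LL_\alpha)\le\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The first assertion is Theorem~\ref{bounds} with $\delta=\alpha$. For the
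second, take $\alpha=\om_1$ and $\Om=\om_2$. The class $\LL_{\om_1}$ contains
all countable scattered orders. Every other countable order is bi-embeddable
with $\mathbb Q$, which lies strictly above them all. Hence
$o(\LL)=o(\LL_{\om_1})+1$.
\end{proof}

\end{document}
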